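\documentclass[letterpaper]{article}

\usepackage{amsmath,amsthm,amssymb,amsfonts,mathrsfs}
\usepackage[margin=1in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Gh}{\widehat{G}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\St}{St}

\begin{document}

\title{The Bernstein Center of a $p$-adic Linear Algebraic Group}
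\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bernstein proved that the center of the category of smooth representations of a reductive $p$-adic group is an algebra of regular functions on the dual space. Campbell proved that for a unipotent $p$-adic group it is the algebra of locally constant functions. We determine the center for every linear algebraic group over a finite extension of $\Q_p$, connected or not. A function on the dual space comes from the center if and only if it is regular along families of unramified twists and locally constant for an exact version of the Fell topology. The two conditions are imposed separately, with no uniformity. The same description holds for the subcategories attached to strata of the dual space. In an appendix we also remove the admissibility hypothesis from Campbell's theorem on unions of compact open subgroups.
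\end{abstract}

\section{Introduction}
\label{intro}

In this section we give the definitions and state the results. The proofs occupy the later sections, in the same order.

Let $F$ be a finite extension of $\Q_p$ and let $G$ be the group of $F$-points of a linear algebraic group over $F$. An element of the Bernstein center $\mathscr{Z}(G)$ acts on each irreducible smooth representation by a scalar, so it defines a function on the smooth dual $\Gh$. Our goal is to say which functions arise. For connected reductive groups they are the functions which are regular on the variety of cuspidal data, by the theorem of Bernstein \cite{Be}. For unipotent groups they are the functions which are locally constant in the Fell topology, by the theorem of Campbell \cite{Ca}. A general group has both complex and $p$-adic parameters in its dual, its irreducible representations need not be admissible, and they can degenerate to whole families of representations. We shall prove that the answer is nevertheless always the same: $\mathscr{Z}(G)$ consists of the functions which are both regular and locally constant. This is the case $W=\Gh$ of Theorem \ref{bernstein} below.

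\subsection{Basic notions}

All representations are smooth and complex, and $\cR(G)$ denotes their category. We regard the Hecke algebra $\cH=\cH(G)$ as the convolution algebra of locally constant compactly supported measures, and identify $\cR(G)$ with the category of nondegenerate $\cH$-modules. Ideals are two-sided, and $\ker\pi$ is the annihilator of $\pi$ in $\cH$. Since $\cH$ has countable dimension, Schur's lemma holds. We write $e_K$ for the Haar probability measure on a compact subgroup $K$. For a closed subgroup $Q$ we put
\[ \ind_Q^G\sigma=\cH(G)\otimes_Q\sigma . \]
This is induction with compact supports of the twist of $\sigma$ by a ratio of modulus characters.

For $W\subset\Gh$, let $\cR(G)_W$ be the full subcategory of representations whose irreducible subquotients all lie in $W$. It is closed under subquotients, extensions and direct sums, so every representation $L$ has a largest subrepresentation $L_W$ in $\cR(G)_W$. We write $\mathscr{Z}_W(G)$ for the algebra of endomorphisms of the identity functor of $\cR(G)_W$.

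\begin{definition}
A subset $S\subset\Gh$ is \emph{pure} if $L/L_S\in\cR(G)_{\Gh\setminus S}$ for every $L\in\cR(G)$. In that case we call $\cH_S$ a \emph{pure ideal}. A \emph{stratum} is a set $W=S_1\setminus S_0$, where $S_0\subset S_1$ are pure.
\end{definition}

The whole dual space is a stratum. So is any union of Bernstein components of a connected reductive group. For a unipotent group the strata are exactly the locally closed sets (see the appendix), which are the sets considered in \cite{Ca}.

\subsection{The dual space and its exact Fell topology}

\begin{definition}
For $\pi\in\Gh$ and a finite-dimensional subspace $\cF\subset\cH$, put
\[ \mathscr{U}(\pi,\cF)=\{\sigma\in\Gh \mid \cF\cap\ker\sigma\subset\ker\pi\}. \]
If $\sigma\in\mathscr{U}(\pi,\cF)$ then $\mathscr{U}(\sigma,\cF)\subset\mathscr{U}(\pi,\cF)$. Hence these sets form a basis of open neighborhoods of $\pi$ for a topology, which we call the \emph{exact Fell topology}.
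\end{definition}

To explain the name, let $\cF$ be the space of $K$-bi-invariant measures supported on a compact set $C=KCK$, where $K$ is a compact open subgroup. Then $\sigma\in\mathscr{U}(\pi,\cF)$ means that every $K$-bi-invariant matrix coefficient of $\pi$ is \emph{equal} on $C$ to a sum of matrix coefficients of $\sigma$. The Fell topology asks only for approximation. For unipotent groups the two topologies agree (see the appendix). In that case they were studied by Gelfand and Kazhdan \cite{GK}, and Boyarchenko and Sabitova \cite{BS} identified them with the quotient topology on the space of coadjoint orbits. From now on, ``locally constant'' refers to the exact Fell topology.

\subsection{Standard families and regular functions}

Let $Q\subset G$ be the group of $F$-points of an algebraic subgroup. Let $Q^1$ be the common kernel of the absolute values of the $F$-rational characters of $Q$. The unramified characters of $Q$ form a complex torus $X=X(Q)=\Hom(Q/Q^1,\C^\times)$, with coordinate ring $\C[X]=\C[Q/Q^1]$. For $\sigma\in\widehat{Q}$ consider
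\[ M=\ind_Q^G(\sigma\otimes\C[X]). \]
Using a continuous section of $G\to G/Q$, one sees that $M$ is a free $\C[X]$-module. Its fiber at $\chi\in X$ is $M_\chi=\ind_Q^G(\sigma\otimes\chi)$. We say that a property holds at a \emph{very general} point of an irreducible complex variety if it holds outside a countable union of proper closed subvarieties.

\begin{definition}
We call $M$ a \emph{standard family} over $X$ if $M_\chi$ is irreducible for very general $\chi$. A function $\phi$ on a stratum $W$ is \emph{regular} if for every standard family $M\in\cR(G)_W$ there is $\phi_M\in\C[X]$ such that $\phi(\pi)=\phi_M(\chi)$ whenever $\pi$ is an irreducible quotient of $M_\chi$.
\end{definition}

For a connected reductive group, the families parabolically induced from cuspidal representations are standard. For a unipotent group $X$ is always a point, and every function is regular.

\subsection{Good families}

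Our first theorem provides a large supply of standard families which behave like Bernstein's projective generators. Call commuting elements $T_1,\dots,T_d\in\cH$ \emph{independent} if, for every nonzero polynomial $f$ in $d$ variables and every $h\in\cH$,
\[ f(T_1,\dots,T_d)h=0\quad\Longrightarrow\quad (T_1\cdots T_d)^jh=0\ \text{ for some } j. \]

\begin{definition}
A standard family $M$ over a torus $X$ of dimension $d$ is \emph{good} if there are a pure ideal $P$ and an idempotent $\epsilon\in\cH/P$ with the following properties, where $E=\epsilon(\cH/P)\epsilon$.
\begin{itemize}
\item[(G1)] As a representation of $G$, $M$ is a finite direct sum of copies of $(\cH/P)\epsilon$.
\item[(G2)] The center $Z$ of $E$ is a finitely generated algebra, and $E$ is a finite $Z$-module.
\item[(G3)] $M_\chi$ is unitary for all $\chi$ in some coset $X_u$ of the maximal compact subgroup of $X$.
\item[(G4)] There are independent $T_1,\dots,T_d\in\cH$ such that each $T_i\epsilon$ is a unit of $E$.
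\end{itemize}
\end{definition}

An irreducible representation $\pi$ is a quotient of such a family if and only if $P\pi=0$ and $\epsilon\pi\neq0$.

\begin{theorem}
\label{families}
For every prime ideal $\fp$ of $\cH$ there is a good family with $P\subset\fp$ and $\epsilon\notin\fp/P$. In particular, every irreducible representation of $G$ is a quotient of a good family.
\end{theorem}

The proof reduces to metaplectic covers of reductive groups by Mackey's method, following the pattern used for unitary representations by Duflo \cite{Du} and by Bekka and Echterhoff \cite{BE}. For those covers we use Bernstein's theory as an input. The work consists in carrying purity and property (G4) through the reduction.

\subsection{Limits of good families}

Fix a stratum $W=S_1\setminus S_0$ and put $P_i=\cH_{S_i}$. Given a regular function $\phi$ on $W$, we let the algebra $\cH[t]=\cH\otimes\C[t]$ act on each $\pi\in W$ with $t=\phi(\pi)$, and on each standard family $M\in\cR(G)_W$ with $t=\phi_M$. The following compactness statement is the heart of the paper.

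\begin{theorem}
\label{limits}
Suppose that $\phi$ is regular and locally constant. Let $s\in P_1[t]$, and let $I_1\subset I_2\subset\cdots$ be ideals of $\cH$ with union $I$. If for each $n$ there is a good family $M_n\in\cR(G)_W$ with $I_nM_n=0$ and $sM_n\neq0$, then there is a good family $M\in\cR(G)_W$ with $IM=0$ and $sM\neq0$.
\end{theorem}

The difficulty is that convergence in the exact Fell topology is very restrictive. Consider the algebra of complex sequences $(a_n)$ which are eventually polynomial in $n$. Its simple modules are the evaluations at the various $n$, together with the points of an affine line, and the analogous topology is discrete. The function equal to $1$ at each $n$ and to $0$ on the line does not come from the algebra. Property (G4) is what excludes this behavior for Hecke algebras.

\subsection{The Bernstein center of $\cR(G)$}

\begin{theorem}
\label{bernstein}
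Let $G$ be the group of $F$-points of any linear algebraic group over a finite extension $F$ of $\Q_p$, and let $W\subset\Gh$ be a stratum. The natural homomorphism $\mathscr{Z}_W(G)\to\Fun(W)$ is injective, and its image consists of the functions which are regular and locally constant.
\end{theorem}

The proof shows that it is enough to test regularity on good families. For unipotent $G$ the theorem is Campbell's. For connected reductive $G$, Bernstein's theorem says that regularity alone suffices. (For disconnected reductive groups, compare the Paley--Wiener theorem of \cite{Co}.) The groups $F$ and $F^\times$ show that in general neither condition can be dropped.

The topology can also tie together families of different dimensions. The group $F^\times\ltimes F$ has an irreducible representation on $C_c^\infty(F\setminus\{0\})$ which is faithful on $\cH$. This point lies in every nonempty open set, so the center is $\C$, although the dual contains all characters of $F^\times$.

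Some hypothesis on $W$ is necessary: if $G=F^\times$ and $W$ is a single point, then $\mathscr{Z}_W(G)$ is a power series ring. We do not treat local fields of positive characteristic. The obstacle is Theorem \ref{families}, from which the other two theorems are deduced with no further use of the structure of $G$.

Campbell proves his theorem for all $\ell_c$-groups, meaning totally disconnected groups which are filtered unions of compact open subgroups, provided that all irreducible representations are admissible. Theorem \ref{elliptic} in the appendix shows that this proviso is unnecessary.

\section{More on Hecke algebras}
\label{hecke}

Inversion and complex conjugation define an involution $h\mapsto h^*$ of $\cH$. It is \emph{proper}, in the sense that $h^*h=0$ implies $h=0$. The same is true of the induced involution of $\cH/\ker\sigma$ when $\sigma$ is unitary. We write $h(1-u)$ for $h-hu$.

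\begin{lemma}
\label{pure}
Let $S$ be pure and $P=\cH_S$.
\begin{enumerate}
\item[(i)] $P$ is an ideal, and $L_S=PL$ for every representation $L$.
\item[(ii)] $P^*=P$. For any $x_1,\dots,x_n\in P$ there are $u,u'\in P$ with $ux_i=x_i=x_iu'$ for all $i$.
\item[(iii)] If $I=I^*$ is an ideal and the involution of $\cH/I$ is proper, then so is that of $\cH/(I+P)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Right multiplications are endomorphisms of the representation $\cH$, so they preserve $P$. The representations $PL$ and $L/PL$ are quotients of sums of copies of $P$ and of $\cH/P$ respectively. This gives (i).

Applying (i) to the subrepresentation of $P^{\oplus n}$ generated by $(x_1,\dots,x_n)$, we obtain $u$. Now let $x\in P$ and choose $w\in P$ with $(1-w)x^*x=0$. Then $y=x(1-w^*)$ satisfies $y^*y=0$. So $y=0$, and $x^*=wx^*\in P$. Thus $P^*=P$, and we obtain $u'$ by applying the involution.

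For (iii), suppose $x^*x\in I+P$ and choose $u\in P$ with $x^*x(1-u)\in I$. Then $y=x(1-u)$ has $y^*y\in I$. So $y\in I$ and $x\in I+P$.
\end{proof}

In particular, for a stratum $W$ the category $\cR(G)_W$ consists of the $L$ with $P_0L=0$ and $P_1L=L$. Recall that an algebra is \emph{semiprimitive} if every nonzero element acts nontrivially on some simple module.

\begin{lemma}
\label{semiprimitive}
A complex algebra of countable dimension with a proper involution is semiprimitive.
\end{lemma}

\begin{proof}
By a theorem of Amitsur \cite{Am}, the Jacobson radical of a complex algebra of countable dimension is nil. If $x$ lies in the radical, then $(x^*x)^{2^j}=0$ for some $j$. Repeated use of properness gives $x=0$.
\end{proof}

It follows that $\cH/P_0$ is semiprimitive. Since $P_1$ kills the irreducible representations outside $S_1$, the algebra $B=P_1/P_0$ acts faithfully on $\bigoplus_{\pi\in W}\pi$. The next lemma uses only this fact and Lemma \ref{pure}.

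\begin{lemma}
\label{glue}
An element of $\mathscr{Z}_W(G)$ which kills every $\pi\in W$ is zero. A function $\phi$ on $W$ comes from $\mathscr{Z}_W(G)$ provided that for each $\pi\in W$ there are $h,h'\in P_1$ with $\pi(h)\neq0$ and
\begin{equation}
\label{multiplier}
\tau(h')=\phi(\tau)\tau(h)\qquad\text{for all }\tau\in W.
\end{equation}
\end{lemma}

\begin{proof}
For $\zeta\in\mathscr{Z}_W(G)$, $h\in B$ and $v\in L\in\cR(G)_W$, naturality gives $\zeta_L(hv)=\zeta_B(h)v$. So if $\zeta$ kills every $\pi\in W$, then $\zeta_B=0$, and therefore $\zeta=0$.

Let $J$ be the set of $h\in P_1$ for which some $h'\in P_1$ satisfies \eqref{multiplier}. It is an ideal containing $P_0$. The representation $P_1/J$ lies in $\cR(G)_W$ and is killed by $J$. By hypothesis no $\pi\in W$ is killed by $J$, so $P_1/J$ has no irreducible subquotient. Hence $J=P_1$. By faithfulness, $h\mapsto h'$ is a well-defined $\cH$-bimodule endomorphism of $B$. Lemma \ref{pure}(ii) shows that $B\otimes_{\cH}L\to L$ is an isomorphism for $L\in\cR(G)_W$. We obtain an element of $\mathscr{Z}_W(G)$, and it acts on $\tau\in W$ by $\phi(\tau)$.
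\end{proof}

We shall often use that a standard family $M$ is free over $\C[X]$. Thus a nonzero vector of $M$, or a nonzero $\C[X]$-linear operator on $M$, remains nonzero in all fibers over a dense open subset of $X$. Here is another consequence.

\begin{lemma}
\label{scalar}
Every $\C[X]$-linear $G$-endomorphism of a standard family is multiplication by an element of $\C[X]$.
\end{lemma}

\begin{proof}
By Schur's lemma, its matrix in a basis is scalar at a Zariski dense set of points.
\end{proof}

Finally we construct independent elements. They are the operators familiar from Jacquet's lemma \cite{Cas}. For a cocharacter $\lambda$ of $G$, let $N(\lambda)$ be the unipotent subgroup consisting of the $g$ with $\lim_{x\to0}\lambda(x)g\lambda(x)^{-1}=1$.

\begin{lemma}
\label{independent}
Let $A\subset G$ be a split torus of dimension $d$, and let $\mathcal{C}\subset X_*(A)\otimes\R$ be a nonempty open cone. There are a cocharacter $\lambda\in\mathcal{C}$, squares $a_1,\dots,a_d$ in $A$, and arbitrarily small compact open subgroups $K\subset G$ such that the elements $T_i=e_Ka_ie_K$ are independent and $T_i=e_Ka_ie_{K\cap N(\lambda)}$.
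\end{lemma}

\begin{proof}
We may assume $d>0$. Embed $G$ in $\GL_n(F)$ so that $A$ is diagonal. Shrink $\mathcal{C}$ to a convex open cone on which no nonzero weight of $A$ in $\mathfrak{gl}_n$ has a zero. Choose linearly independent cocharacters $\lambda=\lambda_1,\dots,\lambda_d$ in $\mathcal{C}$, and put $a_i=\lambda_i(p^{-2})$. The groups $N^\pm=N(\pm\lambda_i)$ do not depend on $i$.

Let $K$ be the intersection of $G$ with a principal congruence subgroup, small enough to lie in the neighborhood $N^-Z_G(A)N^+$ of the identity. Uniqueness of block triangular factorization in $\GL_n$ gives $K=K^-K^0K^+$, where $K^\pm=K\cap N^\pm$ and $K^0=K\cap Z_G(A)$. Hence $e_K=e_{K^-}e_{K^0}e_{K^+}$. Any $a$ in the monoid generated by the $a_i$ satisfies $aK^-a^{-1}\subset K^-$ and $a^{-1}K^+a\subset K^+$. So $T_a=e_Kae_K$ satisfies
\[ T_a=e_Kae_{K^+}=e_{K^-}ae_K,\qquad T_aT_{a'}=T_{aa'}. \]

Suppose $f(T_1,\dots,T_d)h=0$ with $f\neq0$. We may replace $h$ by $e_Kh$. Then $f(a_1,\dots,a_d)$ kills the image of $h$ in the space of $N^-$-coinvariants of $\cH$. Up to a twist by a character, this space is $C_c^\infty(N^-\backslash G)$. The group $\Lambda\cong\Z^d$ generated by the $a_i$ acts freely and properly on $N^-\backslash G$. Restricting functions to its orbits, we see that $C_c^\infty(N^-\backslash G)$ is torsion-free over $\C[\Lambda]$. So the image of $h$ is zero, which means that $e_{N'}h=0$ for some compact open subgroup $N'\subset N^-$. For $a=(a_1\cdots a_d)^j$ with $j$ large we have $a^{-1}K^-a\supset N'$, and then $T_ah=ae_{a^{-1}K^-a}h=0$.
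\end{proof}

\section{The proof of Theorem \ref{families}}
\label{mackey}

We first put the theorem in a form suited to induction. Call a nonzero representation $L$ \emph{prime} if any two nonzero $\End_G(L)$-stable subrepresentations have nonzero intersection. A nonzero $\End_G(L)$-stable subrepresentation of a prime representation $L$ is again prime. A \emph{generalized vector} of a representation $M$ is a $G$-map $\xi:\cH\to M$, written $h\mapsto h\xi$. The group $G$ acts on generalized vectors by $h(g\xi)=(hg)\xi$. For a split torus $A$, let $A^2$ be the subgroup of squares, which has finite index.

\begin{proposition}
\label{induction}
Let $L$ be a prime representation of $G$. There are a pure set $S$ with $L_S=0$ and a standard family $M$ over a torus $X$ with $\Hom_G(M,L)\neq0$, such that:
\begin{enumerate}
\item[(a)] $M$ is a finitely generated projective object of $\cR(G)_{\Gh\setminus S}$.
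\item[(b)] $\End_G(M)$ is a finite module over a finitely generated central subalgebra.
\item[(c)] $M$ satisfies (G3).
\item[(d)] There are a split torus $A\subset G$ with $\dim A=\dim X$ and a nonempty open cone $\mathcal{C}\subset X_*(A)\otimes\R$ with the following property. For each cocharacter $\lambda\in\mathcal{C}$, $M$ has an $N(\lambda)$-invariant generalized vector $\xi$, on which $A^2$ acts through a homomorphism $\kappa:A^2\to\C[X]^\times$, such that $M$ is isomorphic to a finite direct sum of copies of $\cH\xi$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{families}]
Apply the proposition to $L=\cH/\fp$, which is prime because its $\End_G(L)$-stable subrepresentations are ideals. Put $P=\cH_S$, so that $P\subset\fp$. Take $\lambda$, $a_i$ and $K$ from Lemma \ref{independent}, and take $\xi$ from (d). Since $\cH\xi$ is finitely generated, we may choose $K$ so small that $m=e_K\xi$ generates it.

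By (a), the surjection $\cH/P\to\cH\xi$ given by $h\mapsto hm$ has a section $\iota$. Then $\epsilon=\iota(m)$ is an idempotent, and $\iota$ identifies $\cH\xi$ with $(\cH/P)\epsilon$. This gives (G1), and (G2) and (G3) follow from (b) and (c). Next,
\[ T_im=e_Ka_ie_{K\cap N(\lambda)}\xi=e_Ka_i\xi=\kappa(a_i)m. \]
Here $\kappa(a_i)$ restricts to an automorphism of $\cH\xi=\cH a_i\xi$. The automorphisms of $(\cH/P)\epsilon$ are the right multiplications by units of $E$, so (G4) holds. Finally, $\Hom_G(M,L)\neq0$ means that $\epsilon L\neq0$.
\end{proof}

The rest of this section is devoted to Proposition \ref{induction}.

\subsection{Reductive and Heisenberg groups}
\label{base}

Suppose that $G=R\ltimes U$, where $R$ is reductive but possibly disconnected, and that one of the following holds.
\begin{itemize}
\item $U$ is trivial. In this case we put $S=\varnothing$.
\item $U$ is a Heisenberg group, possibly one-dimensional, whose center $V$ is central in $G$ and acts on $L$ by a nontrivial character $\psi$. In this case $S$ is the set of irreducible representations on which $V$ does not act by $\psi$. It is pure, by the remarks at the start of \S\ref{step}.
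\end{itemize}

Let $\mathfrak{w}$ be an $R$-stable complement to the center in the Lie algebra of $U$. It is a symplectic space. Let $H\to R$ be the pullback of the metaplectic double cover, or the trivial double cover if $\mathfrak{w}=0$. A tilde will denote preimages in $H$ or in $H\ltimes U$. Let $\omega$ be the Weil representation of $H\ltimes U$, which is unitary. (When $\mathfrak{w}=0$ it is the product of the sign character and, if $U\neq1$, of $\psi$.) By the Stone--von Neumann theorem \cite[Chapter 2]{MVW}, the functor $\tau\mapsto\tau\otimes\omega$ is an equivalence from genuine representations of $H$ to $\cR(G)_{\Gh\setminus S}$. Write $L=L_H\otimes\omega$.

Let $H^0$ be the preimage of the $F$-points $R^0$ of the identity component. We use the following results of Bernstein \cite{Be}, which are proved for finite central extensions in \cite{FP}.
\begin{itemize}
\item Let $CN_0$ run over the parabolic subgroups of $R^0$, with Levi factor $C$, and let $\rho$ run over the irreducible unitary cuspidal representations of $\widetilde{C}$, which are admissible. The normalized induced representations $i_{\widetilde{C}N_0}^{H^0}(\rho\otimes\C[X(C)])$ are finitely generated and projective, and together they generate $\cR(H^0)$.
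\item The center of each Bernstein block is a finitely generated algebra. A finitely generated representation lies in finitely many blocks, and its invariants under any compact open subgroup form a finite module over the center.
\end{itemize}
We also use the geometric lemma of Bernstein and Zelevinsky, for which see \cite{KS} in this setting. It says that the normalized Jacquet module, to a Levi subgroup $\widetilde{C}$, of a representation induced from a cuspidal representation of a Levi subgroup of the same dimension is filtered by the Weyl conjugates of the inducing representation which live on $\widetilde{C}$.

By the first result and Frobenius reciprocity, some $i_{\widetilde{C}N_0}^{H}(\rho\otimes\C[X(C)])$ has a nonzero map to $L_H$. It is finitely generated and projective in $\cR(H)$. Let $A$ be the maximal split central torus of $C$, and put $C'=Z_R(A)$ and $X=X(C')$. The group $C'$ normalizes $N_0$ and contains $C$ as a normal subgroup of finite index. The determinants on the $A$-weight spaces of a faithful representation of $C'$ show that its rational characters restrict to a subgroup of finite index in $X^*(A)$. Hence $\dim X=\dim A$, and $C/C^1$ is a subgroup of finite index in $C'/C'^1$. It follows that a finite multiple of our projective representation is isomorphic to
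\[ i_{\widetilde{C}'N_0}^{H}\big((\ind_{\widetilde{C}}^{\widetilde{C}'}\rho)\otimes\C[X]\big). \]
Now $\ind_{\widetilde{C}}^{\widetilde{C}'}\rho$ is a finite direct sum of irreducible unitary representations. So for one of these, say $\rho'$, the representation
\[ \Pi=i_{\widetilde{C}'N_0}^{H}(\rho'\otimes\C[X]) \]
is finitely generated and projective and has a nonzero map to $L_H$. In particular it is genuine. Put $M=\Pi\otimes\omega$. Then (a) and (c) hold.

To prove (b), let $\mathfrak{z}$ be the product of the centers of the blocks occurring in the finitely generated representation $\Pi|_{H^0}$. Then $\End_{H^0}(\Pi)$ is a finite $\mathfrak{z}$-module. The finite group $H/H^0$ acts on $\mathfrak{z}$. Its invariants form a finitely generated algebra, over which $\mathfrak{z}$ is finite, and they map to the center of $\End_H(\Pi)=\End_G(M)$. This gives (b).

Next we show that a very general fiber is irreducible. The preimage of $A^2$ is central in $\widetilde{C}'$, because commutators define a bimultiplicative pairing $A\times C'\to\{\pm1\}$. Apply Mackey's formula to $\Pi_\chi|_{H^0}$, and then the geometric lemma. We find that the Jacquet module of $\Pi_\chi$ along $N_0$ is filtered by the conjugates of $\rho'\otimes\chi$ under the finite group $\mathrm{Norm}_R(A)/C'$. This group acts faithfully on $A$. So for $\chi$ in a dense open subset of $X$, the preimage of $A^2$ acts on these conjugates by distinct characters, and Frobenius reciprocity gives $\End_H(\Pi_\chi)=\C$. If $\chi$ is moreover unitary, then $\Pi_\chi$ is unitary and admissible, hence irreducible. For each compact open subgroup $K\subset H$, the set of $\chi$ for which $e_K\cH(H)e_K\to\End_\C(\Pi_\chi^K)$ is surjective is Zariski open, and we have just seen that it is nonempty. Letting $K$ run through a countable basis of neighborhoods of the identity proves the claim.

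It remains to write $M$ as an induced family and to prove (d). Choose a nonempty convex open cone $\mathcal{C}$ on which no nonzero weight of $A$ in the Lie algebra of $G$ has a zero, and such that $N(\lambda)\cap R=N_0$ for $\lambda\in\mathcal{C}$. Write $\mathfrak{w}=\mathfrak{w}^+\oplus\mathfrak{w}^0\oplus\mathfrak{w}^-$ according to the signs of the weights on $\mathcal{C}$. Let $U'\subset U$ be generated by the center of $U$ and $\exp(\mathfrak{w}^+\oplus\mathfrak{w}^0)$. Put $Q=C'N_0\ltimes U'$, so that $X(Q)=X$ and $N(\lambda)\subset Q$.

The mixed model \cite[Chapter 2]{MVW} shows that the restriction of $\omega$ to $\widetilde{C}'N_0\ltimes U$ is compactly induced from a representation $\omega_0$ of $\widetilde{Q}$. The restriction of $\omega_0$ to $U'$ is the irreducible Heisenberg representation of $U'/\exp\mathfrak{w}^+$. Consequently
\[ M=\ind_Q^G(\sigma\otimes\C[X]), \]
where $\sigma$ is an unramified twist of the irreducible representation $\rho'\otimes\omega_0$ of $Q$. So $M$ is a standard family.

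Since $A$ centralizes $U'/\exp\mathfrak{w}^+$, Schur's lemma shows that $A^2$ acts on $\sigma$ by scalars. Any element of $N(\lambda)$ can be conjugated by $A^2$ into the stabilizer of a given vector, so $N(\lambda)$ acts trivially on $\sigma$. The normal subgroup $A^2Q^1$ has finite index in $Q$. Hence $\sigma|_{Q^1}$ is a finite direct sum of $Q$-conjugates of an irreducible subrepresentation $\sigma^1$. Therefore $\sigma\otimes\C[X]\cong\ind_{Q^1}^Q(\sigma|_{Q^1})$ is a finite direct sum of copies of $\ind_{Q^1}^Q\sigma^1$, and the latter is the subrepresentation generated by $v\otimes1$ for any nonzero $v\in\sigma^1$. The generalized vector $h\xi=h\otimes(v\otimes1)$ now satisfies (d).

\subsection{The inductive step}
\label{step}

Let $V=\exp\mathfrak{v}$ be an abelian normal unipotent algebraic subgroup of $G$. A nontrivial additive character of $F$ identifies $\widehat{V}$ with $\mathfrak{v}^*$. By Rodier's theorem \cite{Ro} (see also \cite[Appendix A]{Ca}), the Fourier transform $\cH(V)\cong C_c^\infty(\widehat{V})$ turns a representation $L$ of $G$ into the space of compactly supported sections of an equivariant sheaf on $\widehat{V}$. For a $G$-invariant open set $\Omega\subset\widehat{V}$, put $L[\Omega]=C_c^\infty(\Omega)L$. The nonzero stalks of $L[\Omega]$ lie in $\Omega$, and those of $L/L[\Omega]$ lie outside it. Hence $S(\Omega)=\{\pi\in\Gh\mid\pi[\Omega]=\pi\}$ is pure.

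We need two facts from \cite[\S\S2, 6]{BZ}. First, the $G$-orbits in $\widehat{V}$ are locally closed. Second, if $G_1$ is the stabilizer of $\psi\in\widehat{V}$, then $\ind_{G_1}^G$ is an equivalence from representations of $G_1$ on which $V$ acts by $\psi$ to representations of $G$ whose nonzero stalks lie in the orbit $G\psi$.

\begin{proof}[Proof of Proposition \ref{induction}]
We use induction on the dimension of the algebraic group and then on its number of components. By \S\ref{base} we may assume that its unipotent radical $U=\exp\mathfrak{u}$ is nontrivial. Choose a nontrivial $V$ as above, of dimension at least two if this is possible.

Let $\Sigma\subset\widehat{V}$ be the closure of the set of points where $L$ has a nonzero stalk. Since $L$ is prime and $L[\Omega_1]\cap L[\Omega_2]=L[\Omega_1\cap\Omega_2]$, any two nonempty invariant open subsets of $\Sigma$ meet. By Baire's theorem and second countability, $\Sigma$ contains a dense orbit $G\psi$. This orbit is locally closed, so both
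\[ \Omega=\widehat{V}\setminus\Sigma\qquad\text{and}\qquad\Omega'=\Omega\cup G\psi \]
are open. We have $L[\Omega]=0$, and $L[\Omega']$ is nonzero and prime. Let $G_1$ be the stabilizer of $\psi$, and let $V_0\subset V$ correspond to the kernel of the linear form defining $\psi$. Put $\overline{G}=G_1/V_0$. This is the group of $F$-points of the algebraic quotient, because unipotent groups over $F$ have trivial Galois cohomology.

Suppose first that the induction hypothesis does not apply to $\overline{G}$. Then $V_0=1$ and $G_1=G$. So $V$ is one-dimensional and central, and it acts on $L$ by $\psi\neq1$. By the choice of $V$, every characteristic abelian ideal of $\mathfrak{u}$ has dimension at most one. Thus $\mathfrak{v}$ is the center of $\mathfrak{u}$. If $\mathfrak{u}$ had class $c\geq3$, the $(c-1)$st term of its lower central series would be abelian of dimension at least two. So $U$ is a Heisenberg group, and a Levi decomposition of $G$ puts us in the situation of \S\ref{base}.

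Otherwise, write $L[\Omega']=\ind_{G_1}^G\overline{L}$, where $\overline{L}$ is a prime representation of $\overline{G}$ on which the central subgroup $V/V_0$ acts by $\psi$. The induction hypothesis provides $\overline{S}$ and a standard family $\overline{M}$ over some $X$. By Lemma \ref{scalar}, each element of $V/V_0$ acts on $\overline{M}$ by an element of $\C[X]^\times$. That element has finite order by smoothness, so it is constant. Since $\overline{M}$ has a nonzero map to $\overline{L}$, the group $V$ acts on $\overline{M}$ by $\psi$. Put
\[ M=\ind_{G_1}^G\overline{M},\qquad S=S(\Omega)\cup\{\ind_{G_1}^G\tau\mid\tau\in\overline{S},\ V\text{ acts on }\tau\text{ by }\psi\}. \]

The equivalence of categories and induction in stages show that $M$ is a finitely generated standard family over $X$, that it has a nonzero map to $L$, and that it satisfies (b). Property (c) holds because $\ind_{G_1}^G$ differs from unitary induction by an unramified twist. For any representation $L'$ of $G$, we can refine the filtration $L'[\Omega]\subset L'[\Omega']\subset L'$ by applying the purity of $\overline{S}$ to its middle quotient. This shows that $S$ is pure and that $L_S=0$. If $L'\in\cR(G)_{\Gh\setminus S}$, then $L'[\Omega]=0$ and $\Hom_G(M,L')=\Hom_G(M,L'[\Omega'])$. This is an exact functor of $L'$ by the projectivity of $\overline{M}$, so (a) holds.

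For (d), lift the split torus attached to $\overline{M}$ isomorphically to a split torus $A\subset G_1$, and keep the same cone. Fix $\lambda\in\mathcal{C}$, and put $N=N(\lambda)\subset G$ and $N_1=N\cap G_1$. Regard the given generalized vector of $\overline{M}$ as a generalized vector $\xi_1$ for $G_1$. It is $N_1$-invariant. For $h\in\cH(G)$ define $h\otimes\xi_1=h\otimes e_{K_1}\xi_1\in M$, where $K_1\subset G_1$ is any compact open subgroup with $he_{K_1}=h$. We set
\[ h\xi=\int_{N/N_1}hn\otimes\xi_1\,dn. \]

To see that this makes sense, note that orbits of unipotent groups in affine varieties are Zariski closed, and that by the vanishing of Galois cohomology $N$ is transitive on the $F$-points of the orbit of $\psi$. So $n\mapsto n\psi$ is a closed embedding $N/N_1\to\widehat{V}$. For $\mu\in\cH(V)$ with Fourier transform $\widehat{\mu}$ we have
\begin{equation}
\label{cutoff}
h\mu n\otimes\xi_1=\widehat{\mu}(n\psi)\,hn\otimes\xi_1 .
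\end{equation}
Choose a compact open subgroup $K\subset G$ with $he_K=h$. Taking $\mu=e_{K\cap V}$ in \eqref{cutoff}, we see that the locally constant integrand has compact support.

Clearly $\xi$ is $N$-invariant. The group $A^2$ acts on it by the product of the character attached to $\xi_1$ and a modulus character of $N/N_1$. Finally, choose $\mu$ so that $\widehat{\mu}$ restricts on $N\psi$ to the indicator function of $(K\cap N)\psi$. By \eqref{cutoff}, $h\mu\xi$ is a nonzero multiple of $h\otimes\xi_1$. Hence $\cH(G)\xi=\ind_{G_1}^G(\cH(G_1)\xi_1)$, and $M$ is a finite direct sum of copies of this representation.
\end{proof}

\section{The proof of Theorem \ref{limits} and a useful lemma}
\label{limitproof}

We begin with the consequences of (G1) and (G2). By (G1), $\End_G(M)$ is a matrix algebra over $E^{\mathrm{op}}$, so we may identify its center with $Z$. We write $Y$ for the variety of maximal ideals of $Z$.

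\begin{lemma}
\label{good}
Let $M$ be a good family over a torus $X$ of dimension $d$.
\begin{enumerate}
\item[(i)] $Z$ is a subalgebra of $\C[X]$ over which $\C[X]$ is finite. So $Y$ is irreducible of dimension $d$.
\item[(ii)] If $I$ is an ideal of $\cH$ with $IM\neq0$, then $\epsilon I\epsilon$ contains a nonzero element of $Z$.
\item[(iii)] If $M$ has an irreducible quotient in $W$, then $M\in\cR(G)_W$.
\item[(iv)] Suppose that $M\in\cR(G)_W$ and that $\phi$ is regular on $W$. Then $\phi_M\in Z$. If $\tau$ is an irreducible quotient of $M$, then $\phi_M$ acts on $\epsilon\tau$ by $\phi(\tau)$, and every $G$-map $M\to\tau$ is $\cH[t]$-linear.
\end{enumerate}
\end{lemma}

\begin{proof}
Lemma \ref{scalar} gives $Z\subset\C[X]\subset\End_G(M)$, and (i) follows from (G2).

Any two nonzero elements of $E$ act nontrivially on $\epsilon M_\chi$ for very general $\chi$, and this is a simple $E$-module. So $E$ is prime. It is therefore torsion-free over $Z$, and it becomes a finite-dimensional simple algebra over the fraction field of $Z$. Thus every nonzero ideal of $E$ contains a nonzero element of $Z$. If $IM\neq0$, then $\epsilon I\epsilon$ acts nontrivially on a very general fiber. This proves (ii).

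For (iii), it suffices to show that a pure ideal $P'$ with $P'M\neq0$ has $P'M=M$. Choose a nonzero $g\in Z\cap\epsilon P'\epsilon$, and $u\in P'$ with $ug=g$. Then $(u\epsilon-\epsilon)g=0$. As $M$ is torsion-free over $Z$, we get $u\epsilon=\epsilon$, and so $P'M=M$.

For (iv), consider $\Hom_G(M,\tau)$, which is a finite sum of copies of $\epsilon\tau$. It is finite-dimensional, and $Z$ acts on it by a character. An eigenvector of $\C[X]$ with eigenvalue $\chi$ gives a surjection $M_\chi\to\tau$. So $\phi(\tau)$ is the only eigenvalue of $\phi_M$. If $\tau=M_\chi$ with $\chi$ very general, the fiber of the finite map $X\to Y$ through $\chi$ is reduced. Then $\C[X]$ acts semisimply, and $\phi_M$ acts by a scalar. The algebra $\End_G(M)$ acts faithfully on the sum of these spaces $\Hom_G(M,M_\chi)$. Hence $\phi_M$ is central, and it acts on $\Hom_G(M,\tau)$ by the scalar $\phi(\tau)$ for every $\tau$.
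\end{proof}

For the rest of this section we assume the hypotheses of Theorem \ref{limits}. Let $X_n$ be the base of $M_n$, and put $\phi_n=\phi_{M_n}$. Let $\cA$ be the quotient of $\cH[t]$ by the ideal of elements which kill $M_n$ for all large $n$. Thus a relation in $\cA$ holds on $M_n$ for all large $n$, while a nonzero element of $\cA$, such as $s$, acts nontrivially on infinitely many $M_n$. By Schur's lemma, a simple $\cH[t]$-module is a pair $(\pi,c)$, where $\pi\in\Gh$ and $t$ acts by $c\in\C$.

The plan is to find a simple $\cA$-module $(\pi,c)$ not killed by $s$, and a good family $M$ with quotient $\pi$, whose algebra $E$ acts on a nonzero subspace of $M_n$. From that action we construct fibers of the $M_n$ which converge to a very general point of $M$.

\begin{lemma}
\label{limitsemiprimitive}
The algebra $\cA$ is semiprimitive.
\end{lemma}

\begin{proof}
Let $\phi_n^*\in\C[X_n]$ be the regular function which equals the complex conjugate of $\phi_n$ on the Zariski dense coset of (G3). Let $\cH[t,t^*]$ act on $M_n$ with $t^*=\phi_n^*$. On each fiber over that coset, the evident involution of $\cH[t,t^*]$ gives the adjoint. So the quotient of $\cH[t,t^*]$ by the elements which kill $M_n$ for all large $n$ has a proper involution, and it is semiprimitive by Lemma \ref{semiprimitive}. It contains $\cA$. Its simple modules remain simple over $\cA$, since $t^*$ acts on them by scalars.
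\end{proof}

The next lemma is an algebraic counterpart of the classical fact that a nonzero type I $C^*$-algebra has a nonzero element of bounded rank. We use the standard polynomial
\[ \St_{2k}(x_1,\dots,x_{2k})=\sum_w\mathrm{sgn}(w)\,x_{w(1)}\cdots x_{w(2k)} . \]
It vanishes identically on $n\times n$ matrices if and only if $n\leq k$ \cite{AL}.

\begin{lemma}
\label{rank}
The ideal $\cA s\cA$ contains a nonzero element $b$ whose rank on simple $\cA$-modules is bounded.
\end{lemma}

\begin{proof}
Suppose not. Starting from $b_1=s$, we construct nonzero elements
\begin{equation}
\label{recursion}
b_{k+1}=\St_{2k}(b_kx_{k,1},\dots,b_kx_{k,2k})\,b_k\ \in\ b_k\cA b_k .
\end{equation}
Indeed, the image of $b_k$ in some simple module contains a subspace of dimension $k+1$. By Jacobson's density theorem, every endomorphism of this subspace is induced by an element $b_kx$. So the $x_{k,i}\in\cA$ can be chosen with $b_{k+1}\neq0$.

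Choose an ideal of $\cA$ maximal among those containing no $b_k$, and let $\mathfrak{q}$ be its preimage in $\cH[t]$. Two strictly larger ideals contain a common $b_k$, so their product contains $b_{k+1}$. Thus $\mathfrak{q}$ is prime, and since $t$ is central, so is $\mathfrak{q}\cap\cH$. Apply Theorem \ref{families} to this ideal of $\cH$, obtaining $P$ and $\epsilon$. Then $\cH[t]/\mathfrak{q}$ is a quotient of $(\cH/P)[t]$ in which $\epsilon\neq0$. By maximality, the image of some $b_k$ lifts to a finite sum $b_k'=\sum x_i\epsilon y_i$ in $(\cH/P)[t]$.

By (G2), the rank of $\epsilon$ on simple $(\cH/P)[t]$-modules is bounded. Hence so is that of $b_k'$, say by $l\geq k$. Lift the elements $x_{j,i}$ and define $b_j'$ for $j>k$ by \eqref{recursion}. These elements also have rank at most $l$, so $b_{l+1}'$ kills every simple $(\cH/P)[t]$-module. The algebra $\cH/P$ is semiprimitive by Lemmas \ref{pure} and \ref{semiprimitive}. Specializing $t$, we see that $(\cH/P)[t]$ is semiprimitive too. So $b_{l+1}'=0$, which contradicts the choice of $\mathfrak{q}$.
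\end{proof}

Fix such an element $b$, and put $J=\cA b\cA$. Choose a simple $\cA$-module $(\pi,c)$ on which $b$ attains its maximal rank $\nu\geq1$. This module is killed by $P_0$ and not by $s$, so $\pi\in W$. By Theorem \ref{families} there is a good family $M$ with quotient $\pi$, and $M\in\cR(G)_W$ by Lemma \ref{good}(iii). From now on $P$, $\epsilon$, $E$, $Z$, $Y$ and $T_1,\dots,T_d$ refer to $M$. Let $e,z\in\cH$ be lifts of $\epsilon,\phi_M\in E$, and let $\overline{P}$ be the image of $P[t]$ in $\cA$.

\begin{lemma}
\label{cut}
For every finite subset $\Delta\subset J\cap\overline{P}$ there is an $\cA$-bimodule map $\theta:J\to J$ which kills $\Delta$, and such that on $(\pi,c)$ each $\theta(x)$ acts as a fixed nonzero scalar multiple of $x$.
\end{lemma}

\begin{proof}
Choose $u\in P$ with $ux=x$ for all $x\in\Delta$. Then we can write the elements of $\Delta$ as sums of terms $ux_iby_i$, with finitely many terms in all. Choose $u'\in P$ such that $ux_ib(1-u')=0$ for every $i$.

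Let $\Phi$ be a central polynomial for $\nu\times\nu$ matrices \cite{Fo}. This is a noncommutative polynomial without constant term whose values on such matrices are scalars, not all zero. It vanishes on smaller matrices, as one sees by embedding them in a corner. Since $u'$ kills $\pi$, the density theorem provides $w_1,\dots,w_m\in\cA$ such that
\[ \gamma=\Phi\big(b(1-u')w_1,\dots,b(1-u')w_m\big) \]
is nonzero on the image of $b$ in $(\pi,c)$. For every simple $\cA$-module $\tau$, the element $\gamma$ acts on $b\tau$ by a scalar $\theta_\tau$. Define
\[ \theta\Big(\sum xby\Big)=\sum x\gamma by . \]
On $\tau$ the right side acts as $\theta_\tau\sum xby$, so $\theta$ is well defined by Lemma \ref{limitsemiprimitive}. Every monomial in $\gamma$ begins with $b(1-u')$. Hence $ux_i\gamma=0$, and $\theta$ kills $\Delta$.
\end{proof}

The set $\mathcal{N}=\{h\in\cH\mid h\epsilon\in E\}$ is a subalgebra, and $h\mapsto h\epsilon$ is a surjective homomorphism $\mathcal{N}\to E$. Put
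\[ q_n=1\otimes\phi_n-\phi_M\otimes1\ \in\ Z\otimes\C[X_n]. \]

\begin{lemma}
\label{model}
Let $\cF\subset\mathcal{N}$ be finite-dimensional. For infinitely many $n$ there is a nonzero $\C[X_n]$-submodule $D\subset M_n$, with a unital $\C[X_n]$-linear action of $E$, such that:
\begin{enumerate}
\item[(i)] each $h\in\cF$ preserves $D$ and acts on it as $h\epsilon\in E$;
\item[(ii)] $D$ is torsion-free over $Z$;
\item[(iii)] if $c\neq\phi(\pi)$, then $q_n$ is not locally nilpotent on $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Enlarge $\cF$ so that $\cF\epsilon$ generates $E$, and so that $\cF$ contains
\[ T_1,\dots,T_d,\quad e,\quad z,\quad ee^*,\quad ez^*,\quad ze^*,\quad zz^* . \]
Let $h_1,\dots,h_l$ be a basis of $\cF$. By (G2), $E$ is a finitely presented algebra. So finitely many noncommutative polynomials $f_k$ generate the ideal of relations among the $h_a\epsilon$.

Let $J'$ be the image of $J$ in $\cA/\overline{P}$. Then $\epsilon J'\epsilon$ is an ideal in a quotient of the Noetherian ring $E[t]$, and it acts nontrivially on $(\pi,c)$. Choose $r_1,\dots,r_m\in J$ whose images generate it as a right ideal of that quotient. For suitable $\alpha_{aij}\in\cA$, the elements
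\[ h_ar_i-\sum_jr_j\alpha_{aij}\qquad\text{and}\qquad f_k(h_1,\dots,h_l)r_i \]
lie in $J\cap\overline{P}$. Choose $\theta$ as in Lemma \ref{cut} killing all of them. Lift the $\theta(r_i)$ to $r_i'\in\cH[t]$, and lift the $\alpha_{aij}$ as well. For large $n$, the identities
\[ h_ar_i'=\sum_jr_j'\alpha_{aij},\qquad f_k(h_1,\dots,h_l)r_i'=0 \]
hold on $M_n$. So $D=\sum_ir_i'M_n$ is an $E$-module satisfying (i).

Some $\theta(r_i)$ is nonzero on $(\pi,c)$, so $D\neq0$ for infinitely many $n$. If $c\neq\phi(\pi)$, then $(t-z)\theta(r_i)$ is nonzero as well, since by Lemma \ref{good}(iv) it acts on $(\pi,c)$ as $(c-\phi(\pi))\theta(r_i)$. In that case $q_nD\neq0$ for infinitely many $n$, and we keep only those $n$.

For (ii), suppose that a nonzero $g\in Z$ kills $w\in D$. The commuting elements $T_i\epsilon$ generate over $Z/gZ$ a commutative subalgebra of $E/gE$ which is finite over $Z/gZ$. This subalgebra is zero or has dimension less than $d$. So some nonzero polynomial $f$ has $f(T_1\epsilon,\dots,T_d\epsilon)\in gE$, and $f(T_1,\dots,T_d)w=0$. By (G1), $M_n$ embeds in a finite sum of copies of $\cH/P'$ for some pure ideal $P'$. If $h\in\cH$ represents a coordinate of $w$, then Lemma \ref{pure}(ii) gives $u\in P'$ with $f(T_1,\dots,T_d)h(1-u)=0$. By independence, a power of $T_1\cdots T_d$ kills $h(1-u)$. Hence a power of $T_1\cdots T_d$ kills $w$. But the $T_i$ act invertibly on $D$ by (G4), so $w=0$.

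For (iii), consider the operators $\beta=\phi_ne-z$ and $\beta^*=\phi_n^*e^*-z^*$ on $M_n$. They are adjoint on the fibers over the coset of (G3). By (i), $\beta$ acts on $D$ as $q_n$, and $\beta\beta^*$ acts on $D$ as the element $q_n\cdot\epsilon\beta^*\epsilon$ of $E\otimes\C[X_n]$. Suppose that the central element $q_n$ is locally nilpotent on $D$. Then so is $\beta\beta^*$. Being self-adjoint, $\beta\beta^*$ kills the image of $D$ in each of these fibers. For $w$ in that image we get successively $\beta\beta^*\beta w=0$, $\beta^*\beta w=0$ and $\beta w=0$. The coset is Zariski dense, so $q_nD=0$, contrary to our choice of $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{limits}]
We show that $IM=0$ and $c=\phi(\pi)$. The second statement implies $sM\neq0$, because $(\pi,c)$ is then a quotient of the $\cH[t]$-module $M$.

Write $\mathcal{N}$ as an increasing union of finite-dimensional spaces $\cF_j$. Lemma \ref{model} gives $n_1<n_2<\cdots$ and submodules $D_j\subset M_{n_j}$. Choose an associated prime of $D_j$ over the Noetherian ring $Z\otimes\C[X_{n_j}]$. It defines an irreducible subvariety $\Gamma_j\subset Y\times X_{n_j}$ and an embedding $\C[\Gamma_j]\subset D_j$. Since $D_j$ is torsion-free over both $Z$ and $\C[X_{n_j}]$, the variety $\Gamma_j$ dominates both factors. An element lying in all associated primes is locally nilpotent. So if $c\neq\phi(\pi)$, we can and do choose $\Gamma_j$ so that $q_{n_j}$ does not vanish identically on it.

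For very general $x\in X_{n_j}$, the fiber $(M_{n_j})_x$ is irreducible and the map
\begin{equation}
\label{injective}
\C[\Gamma_j]/\mathfrak{m}_x\C[\Gamma_j]\longrightarrow(M_{n_j})_x
\end{equation}
is injective. Indeed, $M_{n_j}/\C[\Gamma_j]$ is a countable union of finite $\C[X_{n_j}]$-modules, each free over a dense open set. So its $\mathrm{Tor}_1$ with the residue field at a very general point vanishes.

Now choose $y\in Y$ very general. For every $j$ there is then a point $x_j$ with the two properties just stated, such that $(y,x_j)\in\Gamma_j$, and such that $q_{n_j}(y,x_j)\neq0$ if $c\neq\phi(\pi)$. To see this, note that we must avoid countably many proper closed subsets of each $\Gamma_j$. For very general $y$, the fiber of $\Gamma_j$ over $y$ is nonempty and meets each of them in a subset of smaller dimension, and $\C$ is uncountable. If $IM\neq0$, we also fix a nonzero $g\in Z\cap\epsilon I\epsilon$, using Lemma \ref{good}(ii), and require that $g(y)\neq0$.

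Put $\sigma_j=(M_{n_j})_{x_j}\in W$, and let $\overline{D}_j$ be the image of $D_j$ in $\sigma_j$. It is an $E$-module, because generators of $E$ act through elements of $\cH$. By the injectivity of \eqref{injective}, its annihilator in $Z$ is contained in $\mathfrak{m}_y$. By Nakayama's lemma, $E/\Ann_E\overline{D}_j$ therefore has a simple module killed by $\mathfrak{m}_y$. The finite-dimensional algebra $E/\mathfrak{m}_yE$ has only finitely many simple modules. After passing to a subsequence, we may assume that the same one occurs for all $j$. It has the form $\epsilon\tau$ for an irreducible quotient $\tau$ of $M$, and $\phi(\tau)=\phi_M(y)$.

We claim that $\sigma_j$ converges to $\tau$ in the exact Fell topology. Let $\cF\subset\cH$ be finite-dimensional. Since $\tau$ is irreducible and $\tau(e)\neq0$, an element $h$ lies in $\ker\tau$ as soon as $\tau(eaha'e)=0$ for all $a,a'\in\cH$. For $h\in\cF$ it is enough to test a fixed finite set of pairs $(a,a')$. For these pairs, $ea\cF a'e\subset\cF_j$ when $j$ is large. If $h\in\cF\cap\ker\sigma_j$ for such a $j$, then $\epsilon aha'\epsilon$ kills $\overline{D}_j$, and so it kills $\epsilon\tau$. Thus $h\in\ker\tau$, which proves the claim.

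Each element of $I$ kills $\sigma_j$ for large $j$, so $I$ kills $\tau$. This is incompatible with $g(y)\neq0$, and therefore $IM=0$. Since $\phi$ is locally constant, for large $j$ we have
\[ q_{n_j}(y,x_j)=\phi(\sigma_j)-\phi(\tau)=0 . \]
By the choice of $x_j$, this forces $c=\phi(\pi)$.
\end{proof}

\section{The proof of Theorem \ref{bernstein}}

Theorem \ref{limits} allows us to reduce to a single unitary representation, which is then handled by positivity.

\begin{proof}[Proof of Theorem \ref{bernstein}]
Injectivity is part of Lemma \ref{glue}. Let $\zeta\in\mathscr{Z}_W(G)$, and let $\phi$ be the function it defines. On a standard family in $\cR(G)_W$, $\zeta$ commutes with $\C[X]$, so $\phi$ is regular by Lemma \ref{scalar}. Given $\pi\in W$, choose $h\in P_1$ with $\pi(h)\neq0$. Let $h'\in P_1$ lift $\zeta_B(h)$, and let $\cF$ be the span of $h$ and $h'$. If $\sigma\in W\cap\mathscr{U}(\pi,\cF)$, then $h'-\phi(\sigma)h$ lies in $\cF\cap\ker\sigma\subset\ker\pi$. So $\phi(\sigma)=\phi(\pi)$, and $\phi$ is locally constant.

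Conversely, let $\phi$ be regular and locally constant, and fix $\pi\in W$. Choose a good family $M$ with quotient $\pi$, with its data $P$, $\epsilon$ and $E$. By Lemma \ref{good}(iii) we have $P_1M=M$, so $\epsilon$ and $\phi_M$ have lifts $e,z\in P_1$. By Lemma \ref{pure}(ii) there are $u_1,u_2,\ldots\in P$ such that $u_ju_{j+1}=u_j$, and such that every $x\in P$ satisfies $xu_j=x$ for large $j$. Put
\[ s_j=(te-z)(1-u_j)\ \in\ P_1[t]. \]
Since $s_{j+1}=s_j(1-u_{j+1})$, a module killed by $s_j$ is killed by $s_{j+1}$.

It suffices to prove that some $s_j$ kills every good family in $\cR(G)_W$. Indeed, it then kills every $\tau\in W$, by Theorem \ref{families} and Lemma \ref{good}. So $h=e(1-u_j)$ and $h'=z(1-u_j)$ satisfy \eqref{multiplier}. Since $\pi(h)=\pi(e)\neq0$, Lemma \ref{glue} applies.

Suppose that no $s_j$ has this property. Consider the ideals $I\subset\cH$ such that, for every $j$, some good family in $\cR(G)_W$ is killed by $I$ and not by $s_j$. The zero ideal is one of them. Since $\cH$ has countable dimension, the union of a chain of such ideals is the union of an increasing sequence of them. By Theorem \ref{limits} it is again such an ideal. So Zorn's lemma provides a maximal one, say $\fp$. For each $j$, choose a good family $M_j\in\cR(G)_W$ with $\fp M_j=0$ and $s_jM_j\neq0$.

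Any ideal $I\not\subset\fp$ acts nontrivially on $M_j$ for all large $j$, since otherwise $\fp+I$ would contradict maximality. Two such ideals therefore act nontrivially on a common irreducible fiber of some $M_j$, and so does their product. Thus $\fp$ is prime. Let $M'$, with data $P'$ and $\epsilon'$, be the good family attached to $\fp$ by Theorem \ref{families}. For large $j$, a very general fiber of $M_j$ is irreducible and is killed by $P'$, but not by $\epsilon'$ or by $s_j$. It is therefore a quotient of $M'$. By Lemma \ref{good}(iii) and (iv), $M'\in\cR(G)_W$ and $s_jM'\neq0$ for all $j$.

The compact coset of (G3) is not contained in a countable union of proper subvarieties. So $M'$ has an irreducible unitary fiber $\sigma\in W$ which is killed by no $s_j$. It follows that $x=\phi(\sigma)e-z$ does not lie in $P+\ker\sigma$, for otherwise $x(1-u_j)$ would kill $\sigma$ for large $j$. By Lemmas \ref{pure}(iii) and \ref{semiprimitive}, there is an irreducible $\tau$ killed by $P+\ker\sigma$ with $\tau(x)\neq0$. Then $\epsilon\tau\neq0$, so $\tau$ is a quotient of $M$ and lies in $W$. Lemma \ref{good}(iv) gives
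\[ 0\neq\tau(x)=\big(\phi(\sigma)-\phi(\tau)\big)\tau(e). \]
But $\ker\sigma\subset\ker\tau$, so $\sigma$ lies in every neighborhood of $\tau$, and $\phi(\sigma)=\phi(\tau)$. This contradiction completes the proof.
\end{proof}

\appendix

\section{Unions of compact open subgroups}

Here $G$ is an arbitrary $\ell_c$-group. We assume neither that it is second countable nor that its irreducible representations are admissible. The definitions of strata and of the exact Fell topology still make sense, and Lemma \ref{pure} still holds.

The algebra $\cH$ is the filtered union of the group algebras $\cF=\C[K/K']$, where $K$ is compact open and $K'$ is open and normal in $K$. For such an $\cF$, we have $\sigma\in\mathscr{U}(\pi,\cF)$ if and only if every primitive central idempotent of $\cF$ which is nonzero on $\pi$ is nonzero on $\sigma$. So the exact Fell topology is generated by the sets
\[ \mathscr{V}(K,\rho)=\{\sigma\in\Gh\mid\Hom_K(\rho,\sigma)\neq0\},\qquad\rho\in\widehat{K}, \]
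and its open sets are the sets $\{\sigma\mid P\sigma\neq0\}$, where $P$ is an ideal. Each $P\cap\cF$ has a unit element, so such a set is pure, with ideal $P$. Hence the strata are exactly the locally closed sets.

When all irreducible representations are admissible, Campbell \cite{Ca} shows that the $\mathscr{V}(K,\rho)$ form a basis of the Fell topology. He also shows that irreducible representations are then injective, so that every irreducible subquotient is a quotient. In that case our topology and our categories $\cR(G)_W$ agree with his, and the following theorem is his main result. It can be viewed as an algebraic form of the Dauns--Hofmann theorem \cite{DH}.

\begin{theorem}
\label{elliptic}
Let $G$ be any $\ell_c$-group and let $W\subset\Gh$ be locally closed. Then $\mathscr{Z}_W(G)$ acts on each $\pi\in W$ by scalars, and this identifies it with the algebra of locally constant functions on $W$.
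\end{theorem}

\begin{proof}
The algebra $B=P_1/P_0$ is a filtered union of finite-dimensional semisimple algebras. So any nonzero ideal of $B$ contains a nonzero idempotent $e$, and $e$ acts nontrivially on an irreducible quotient of $Be$. Thus $B$ acts faithfully on $\bigoplus_{\pi\in W}\pi$, and Lemma \ref{glue} is available.

Let $\zeta\in\mathscr{Z}_W(G)$ and $\pi\in W$, and choose an idempotent $e\in B$ with $\pi(e)\neq0$. Since $\zeta_B$ is a bimodule map, $\zeta_B(e)$ is central in $eBe$. It lies in a finite-dimensional semisimple subalgebra with unit $e$. Some primitive central idempotent $e'$ of this subalgebra has $\pi(e')\neq0$, and $\zeta_B(e')=ce'$ for some $c\in\C$. For every $\sigma\in W$ with $\sigma(e')\neq0$, the endomorphism $\zeta_\sigma-c$ kills $e'\sigma$, so it is zero. Thus $\zeta$ acts by the scalar $c$ throughout a neighborhood of $\pi$.

Conversely, let $\phi$ be locally constant and $\pi\in W$. Choose an ideal $P$ with $P\pi\neq0$ such that $\phi$ is constant on $\{\sigma\in W\mid P\sigma\neq0\}$. Take $h\in PP_1$ with $\pi(h)\neq0$, and put $h'=\phi(\pi)h$. These satisfy \eqref{multiplier}, and Lemma \ref{glue} finishes the proof.
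\end{proof}

\end{document}
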